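\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[bookmarks=false]{hyperref}

\title{The Akemann--Ostrand property for $\mathrm{SL}_3(\mathbb Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}
\newcommand{\bp}{\mathbf p}
\newcommand{\oH}{\overline H}
\newcommand{\SL}{\operatorname{SL}}
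\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that $\SL_3(\Z)$ has the Akemann--Ostrand property: its left-right representation is tempered modulo compact operators, even though the group is not bi-exact. The same holds for the cocompact lattices of $\SL_3(\R)$ that come from cubic division algebras over $\Q$. Following Boutonnet, Ioana and Peterson, we cut the Stone-\v{C}ech boundary into pieces by means of proximal dynamics. The singular pieces are treated through a rigidity theorem for quasi-invariant measures.
\end{abstract}

\maketitle

\section{Introduction}

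A countable group $\Gamma$ acts on $\ell^2\Gamma$ by left and by right translations, and the two actions combine into a unitary representation $\pi$ of $\Gamma\times\Gamma$. This representation is \emph{tempered}, that is, weakly contained in the regular representation, only when $\Gamma$ is amenable. Akemann and Ostrand \cite{AO75} discovered that for a free group it becomes tempered once compact operators are neglected. Accordingly, $\Gamma$ is said to have \emph{property (AO)} if
\[
\|\pi(f)\|_{\mathrm{ess}}\le\|f\|_{C^*_r(\Gamma\times\Gamma)}\quad\text{for all }f\in\C[\Gamma\times\Gamma].
\]
We are concerned with the problem of deciding whether $\SL_3(\Z)$ has this property. Much of the interest of (AO) comes from two theorems:
\begin{enumerate}
\item If $\Gamma$ is infinite and has both (AO) and property (T), then $C^*_r(\Gamma)$ is not nuclear in K-theory (Skandalis \cite{Sk88}).
\item If $\Gamma$ is exact and has (AO), then $L\Gamma$ is solid (Ozawa \cite{Oz04}).
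\end{enumerate}

The usual way to establish (AO) is to show that $\Gamma$ is \emph{bi-exact}, meaning that $\Gamma\times\Gamma$ acts amenably on the Stone-\v{C}ech boundary $\partial\Gamma$. This covers hyperbolic groups, rank one lattices and $\Z^2\rtimes\SL_2(\Z)$, see \cite[Chapter 15]{BO08} and \cite{Oz09}. However, it follows from a theorem of Sako \cite{Sa09} that no lattice of $\SL_3(\R)$ is bi-exact. The usual obstruction to (AO) is a subgroup $\Z\times\F_2$. Such a subgroup exists in $\SL_n(\Z)$ for $n\ge4$, but not in $\SL_3(\Z)$.

The case $n=3$ is recorded as open in \cite{BR21} and \cite{Ba24}; a positive answer had been asserted in the earlier preprint \cite{Ra11}, which we do not use. Two partial results are closest to ours. Boutonnet, Ioana and Peterson \cite[Section 6]{BIP21} proved that $\SL_3(\Z)$ is bi-exact towards the regular piece of its boundary. Bassi and R\u{a}dulescu \cite{BR21} proved temperedness for the quasi-invariant measures on certain regions of the boundary, and a mixing property for the remaining ones. Our main result settles the problem.

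\begin{thm}\label{main}
Let $\Gamma$ be $\SL_3(\Z)$, or the group of elements of reduced norm one in an order of a central division algebra of degree $3$ over $\Q$. Then $\Gamma$ has property (AO). In fact, $\Gamma\times\Gamma$ acts by a tempered representation in every covariant representation of $(C(\partial\Gamma),\Gamma\times\Gamma)$.
\end{thm}

Thus $\SL_n(\Z)$ has (AO) exactly when $n\le3$, and statements (1) and (2) apply to these lattices. We also obtain the analogue of the original theorem of Akemann and Ostrand.

\begin{cor}\label{ideal}
For $\Gamma$ as in Theorem \ref{main}, the compact operators form the only non-trivial closed ideal of $C^*(\pi(\Gamma\times\Gamma))$. The quotient is $C^*_r(\Gamma\times\Gamma)$, and the quotient map has no unital completely positive section.
\end{cor}

The proof starts from the main idea of \cite{BIP21}. A sequence going to infinity in $\Gamma$ acts proximally on some Grassmannian, and its attracting point is insensitive to translations on the other side. This splits $\partial\Gamma$ into pieces, each with an equivariant map to a compact homogeneous space. On the regular piece one obtains two full flags, hence amenability. On a singular piece the limit is a point of the space $Y$ of $3\times3$ matrices of rank two, taken up to scalars. Such a point $y$ determines only the partial flags $x=\ker y^T$ and $x'=\ker y$. What is missing is a line in the plane $\im y$.

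We try to supply the missing line by taking finer limits, which are allowed to depend on a measure on $Y$. We call the outcome a \emph{direction field}, see Definition \ref{direction}. The next theorem describes the measures for which this cannot be done. It uses no arithmetic.

\begin{thm}\label{classification}
Let $\Gamma<\SL_3(\R)$ be discrete, and let $\nu$ be an ergodic $\Gamma\times\Gamma$-quasi-invariant probability measure on $Y$ which has no direction field. Then one of the following holds.
\begin{enumerate}[(i)]
\item The law of $x$, or the law of $x'$, is purely atomic.
\item The law of $x$ is absolutely continuous, and there is $\Phi\in\GL_3(\R)$ such that $x'=\Phi x$ on a set of positive measure.
\item Every covariant representation of $(C_0(Y),\Gamma\times\Gamma)$ with spectral measure $\nu$ is tempered.
\end{enumerate}
\end{thm}

In cases (i) and (ii) we return to $\partial\Gamma$, where integrality provides the missing line. Case (iii) contains Lebesgue measure. There temperedness comes from decay of coefficients and not from amenability, which is how the failure of bi-exactness is circumvented.

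Theorem \ref{classification} is in the spirit of the classification of stationary measures in \cite{BQ11,BRH17,BEFR25}, but quasi-invariant measures seem to call for other tools. We borrow the following ones: tangent measure distributions \cite{MP98,Ho10}, the second variation of entropy under Gaussian noise \cite{PP09}, the Darmois--Skitovich characterization of Gaussian laws, microlocal defect measures \cite{Ta90,Ge91}, and Mautner's argument. Reading a point of the projective line from a frequency or from a secant is familiar from \cite{Bu91,Oz09,CM17}.

We leave two questions open.

\begin{que}
\begin{enumerate}[(a)]
\item Does every discrete subgroup of $\SL_3(\R)$ without a copy of $\Z\times\F_2$ have (AO)?
\item Do the lattices associated with division algebras of prime degree $p\ge5$ have (AO)?
\end{enumerate}
\end{que}

\subsection{Organization of the paper}
Section 2 fixes notation and recalls the results we quote. Section 3 introduces the pieces of the boundary and direction fields. In Section 4 we show that, without a direction field, conditional measures are atomic or absolutely continuous. Section 5 deals with the atomic case. Theorem \ref{classification} is proved in Section 6, and Theorem \ref{main} and Corollary \ref{ideal} in Section 7.

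\section{Notation}

\subsection*{Groups and representations}
We put $V=\R^3$ and $G=\SL_3(\R)$. We identify $V^*$ with $\R^3$, on which $g\in G$ acts by $g^{-T}$. The singular values of $g$ are $s_1\ge s_2\ge s_3$. Throughout, $\Gamma<G$ is discrete and $\Lambda=\Gamma\times\Gamma$. An element $\lambda=(g,h)$ acts on matrices by $a\mapsto gah^{-1}$. We fix a free ultrafilter $\cU$ on $\mathbb N$, and write $\lesssim$ for an inequality up to a constant.

A covariant representation of $(C_0(Z),\Lambda)$ extends to bounded Borel functions, so every invariant Borel subset of $Z$ cuts out a subrepresentation. We call it tempered if the representation of $\Lambda$ is tempered. Temperedness passes to subrepresentations and to direct integrals. We use two theorems of Cowling, Haagerup and Howe \cite[Theorems 1 and 2]{CHH88}.
\begin{itemize}
\item[(T1)] If the diagonal coefficient of a cyclic vector lies in $\ell^{2+\eps}(\Lambda)$ for all $\eps>0$, then the representation is tempered.
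\item[(T2)] In a tempered representation of $G\times G$, the diagonal coefficient of a unit vector fixed by $\mathrm{SO}(3)\times\mathrm{SO}(3)$ is bounded by the Harish-Chandra function.
\end{itemize}
The Harish-Chandra function is in $L^{2+\eps}$ and changes by a bounded factor under bounded translations. So its restriction to $\Lambda$ is in $\ell^{2+\eps}$.

\subsection*{Defect measures}
Let $(\xi_k)$ be a bounded sequence in $L^2(\R^n)$, supported in a fixed compact set and tending weakly to $0$ along $\cU$. Its \emph{defect measure} \cite{Ta90,Ge91} is the positive measure $\sigma$ on $\R^n\times\bP((\R^n)^*)$ given by
\[
\int a\,d\sigma=\lim_\cU\,\langle\operatorname{Op}(a)\xi_k,\xi_k\rangle ,
\]
where $\operatorname{Op}(a)$ is a pseudo-differential operator of order $0$ with principal symbol $a$. It has the following properties.
\begin{itemize}
\item Its projection to $\R^n$ is the weak-* limit of $|\xi_k|^2\,dv$.
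\item Multiplying $\xi_k$ by a continuous function $f$ multiplies $\sigma$ by $|f|^2$.
\item On bounded sets, $\sigma$ is a Lipschitz function of $(\xi_k)$, for the total variation norm and the seminorm $\lim_\cU\|\xi_k\|_2$.
\item The unitary induced by a smooth diffeomorphism transforms $\sigma$ by the cotangent map.
\end{itemize}
All of these follow from the symbolic calculus modulo compact operators. By dominated convergence they remain valid when the vectors depend on a parameter, converge weakly to $0$ for almost every value of it, and the limit is taken after integration.

\section{Boundary pieces and direction fields}

\subsection{Three pieces}
Let $Z_+$, resp.\ $Z_-$, be the set of $\omega\in\partial\Gamma$ along which $s_1/s_2$, resp.\ $s_2/s_3$, stays bounded. These are disjoint invariant open sets, exchanged by $\gamma\mapsto\gamma^{-1}$. Their complement $Z_0$ is a boundary piece in the sense of \cite{BIP21}. Denote by $\cF$ the variety of full flags of $V$.

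\begin{lem}\label{amenable}
A unitary representation of $\Lambda$ on $\mathcal H$ is tempered if there is an equivariant unital completely positive map $C(\cF\times\cF)\to B(\mathcal H)$.
\end{lem}
\begin{proof}
The Stinespring dilation is a covariant representation of $(C(\cF\times\cF),\Lambda)$ which contains the given representation of $\Lambda$. Since $\Lambda$ is discrete in $G\times G$, its action on $\cF\times\cF$ is amenable. So the dilation factors through the reduced crossed product.
\end{proof}

Along $\omega\in Z_0$, the projective limits $a=\lim[\gamma]$ and $b=\lim[\gamma^{-1}]$ have rank one and satisfy $ab=ba=0$. The flags $\im a\subset\ker b$ and $\im b\subset\ker a$ define a continuous equivariant map $Z_0\to\cF\times\cF$. Hence covariant representations carried by $Z_0$ are tempered. This is the argument of \cite[Section 6]{BIP21}.

Along $\omega\in Z_+$, the limit $y(\omega)=\lim[\gamma]$ belongs to
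\[
Y=\{[y]\in\bP(M_3(\R))\mid\operatorname{rank}y=2\},
\]
and $\omega\mapsto y(\omega)$ is continuous and equivariant. For $y\in Y$ we put
\[
x=\ker y^T\in X:=\bP(V^*),\qquad x'=\ker y\in X':=\bP(V),\qquad E_y=\im y=x^\perp .
\]
Then $y$ is an isomorphism $V/x'\to E_y$, defined up to a scalar. So $Y\to X\times X'$ is a fibre bundle with fibre $\PGL_2(\R)$.

\subsection{Direction fields}
Let $\oH_y$ be the quotient of $\bP(E_y\otimes\C)$ by complex conjugation. This is a closed disc. Its interior $H_y$ is the hyperbolic plane of conformal structures on $E_y$, and its boundary is $\bP(E_y)$. A field $\eta$ defined on $S\subset Y$ is \emph{equivariant} if $\eta_{\lambda y}=\lambda\eta_y$ whenever $y$ and $\lambda y$ lie in $S$. Such a field extends uniquely to $\Lambda S$.

\begin{defn}\label{direction}
Let $\nu$ be an ergodic quasi-invariant probability measure on $Y$. A \emph{direction field} is a measurable equivariant field $\eta_y\in\Prob(\oH_y)$, defined on a set of positive measure. If there is none, we say that $\nu$ is \emph{undirected}.
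\end{defn}

A point of $\oH_y$ defines a probability measure on $\bP(E_y)$, namely its visual measure or its Dirac mass. A line in $E_y$ completes both $x$ and $x'$ to full flags. So a direction field gives an equivariant map to $\Prob(\cF\times\cF)$, and Lemma \ref{amenable} applies to every covariant representation with spectral measure $\nu$. The same is true for a Borel equivariant field $\eta_\omega\in\Prob(\oH_{y(\omega)})$ on an invariant Borel subset of $Z_+$.

We say that an equivariant vector bundle over $Y$ has \emph{type $j$} if it is isomorphic to $\Sym^jE$ twisted by a line bundle. The bundles $V/x'$, $T_xX$ and $T_{x'}X'$ have type $1$. The tangent bundle to the fibres of $Y\to X\times X'$ has type $2$. Duality preserves the type, and a tensor product of types $i$ and $j$ is a sum of types $|i-j|,|i-j|+2,\dots,i+j$.

\begin{lem}\label{tensor}
Let $\nu$ be undirected, and let $W$ be a finite sum of bundles of types $\ge1$. Then there is no equivariant field of probability measures on $\bP(W)$. Every equivariant field of probability measures on $W/\pm$ is concentrated at $0$.
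\end{lem}
\begin{proof}
A non-zero vector of type $j$ gives a binary form of degree $j$ up to a scalar, and hence $j$ roots in $\oH_y$. To a non-zero vector of $W$ attach the uniform measure on the roots of its first non-zero component. Integration would then produce a direction field.
\end{proof}

\begin{lem}\label{recurrence}
Let $\nu$ be undirected, $K\subset Y$ of positive measure, and $o_y\in H_y$ a measurable field. Let $\kappa(\lambda,y)\in\R^2$ be a measurable additive cocycle, defined whenever $y,\lambda y\in K$. Then for almost every $y\in K$ the set
\[
\{\lambda^{-1}o_{\lambda y}\mid\lambda y\in K,\ |\kappa(\lambda,y)|\le2\}
\]
accumulates at infinitely many points of $\bP(E_y)$.
\end{lem}
\begin{proof}
For $s\in\R^2$, let $L(y,s)$ be the closure in $\oH_y$ of
\[
\{\lambda^{-1}o_{\lambda y}\mid\lambda y\in K,\ |s+\kappa(\lambda,y)|\le1\}.
\]
Then $L(\lambda y,s+\kappa(\lambda,y))=\lambda L(y,s)$. Call this set small if it is non-empty and has finitely many boundary points. To a small set attach the uniform measure on its boundary points or, if there are none, the Dirac mass at its circumcenter.

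Suppose that the lemma fails. Then there is an invariant subset of $K$ of positive measure on which $L(y,s)$ is small for all $s$ in some ball. Fix a dense sequence $(q_i)$ in $\R^2$, and let $\eta_{y,s}$ be the measure attached to the first small set in the list $L(y,s+q_i)$. We have $\eta_{\lambda y,s+\kappa(\lambda,y)}=\lambda\eta_{y,s}$. Average over $s$ in larger and larger balls. Any weak-* cluster point is a direction field, a contradiction.
\end{proof}

\section{Singular measures give direction fields}

The goal of this section is the following dichotomy.

\begin{prop}\label{dichotomy}
Let $\nu$ be undirected, and let $B'\to B$ be one of the fibrations
\[
X\to\mathrm{pt},\quad X'\to\mathrm{pt},\quad X\times X'\to X,\quad X\times X'\to X',\quad Y\to X\times X'.
\]
The conditional measures on the fibres, for the image $\nu'$ of $\nu$ in $B'$, are either almost all purely atomic or almost all absolutely continuous.
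\end{prop}

By ergodicity, we may assume for a contradiction that they are almost all non-atomic and singular. Generic affine charts identify a conull open subset of $B'$ with an open subset of $B\times W$, where $W=\R^d$ and $d\in\{2,3\}$. We write $p=(b,v)$. The action has the form $\lambda(b,v)=(\lambda b,\lambda_bv)$, and $D_p\lambda$ denotes the derivative of $\lambda_b$. With this cocycle, $W$ is a bundle of type $d-1$.

Let $\beta$ be the image of $\nu'$ in $B$. We write any finite measure $\mu\ll\nu'$ as $\int\delta_b\otimes\mu_b\,d\beta(b)$. We also put $\Lim f(t)=\lim_\cU\frac1k\int_0^kf(t)\,dt$.

\subsection{Sceneries}
Let $\widehat W=\{(z,\ell)\in W\times\bP(W)\mid z\in\ell\}$ be the blow-up of $W$ at the origin, and let $w(z)=(1+|z|)^{-d-6}$. Denote by $\cM$ the space of Radon measures $m$ on $\widehat W$ with $\int w\,dm=1$, with the narrow topology of $wm$. The function
\[
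Q(m)=\int(1+|z|)^5w\,dm
\]
has compact sublevel sets. The group $\GL(W)$ acts continuously on $\cM$, with $g\cdot m$ the normalization of $g_*m$.

For $\mu\ll\nu'$, let $\mu_{p,t}\in\cM$ be the normalized image of $\mu_b$ under the map $z\mapsto(e^t(z-v),\R(z-v))$. This makes sense because $\mu_b$ has no atoms.

\begin{lem}\label{scenery}
There is a measurable field $P_p\in\Prob(\cM)$ such that
\[
\Lim\int f(p,\mu_{p,t})\,d\mu(p)=\iint f(p,m)\,dP_p(m)\,d\mu(p)
\]
for all finite $\mu\ll\nu'$ and all bounded continuous $f$. Almost everywhere, $P_p$ is invariant under dilations, $\int Q\,dP_p<\infty$, and $P_{\lambda p}=D_p\lambda\cdot P_p$.
\end{lem}
\begin{proof}
Tiling $W$ by cubes of diameter $e^{-t}$, we see that
\begin{equation}\label{cover}
\int\frac{(1+e^t|z-v|)^{-d-1}}{\mu_b(B(v,e^{-t}))}\,d\mu_b(v)\lesssim1
\end{equation}
uniformly in $z$, $t$ and $\mu_b$. Integration in $z$ gives
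\begin{equation}\label{moment}
\int Q(\mu_{p,t})\,d\mu(p)\lesssim\|\mu\|.
\end{equation}
So the laws of $(p,\nu'_{p,t})$ under $\nu'$ are tight. We define $P_p$ by disintegrating their $\Lim$. Integrability of $Q$ follows from \eqref{moment}, and invariance under dilations from $\nu'_{p,t+s}=e^s\cdot\nu'_{p,t}$.

Let $k_t(p,dz)$ be the probability measure proportional to $w(e^t(z-v))\,d\nu'_b(z)$. For $h\in L^1(\nu')$ we have
\[
\iint|h(b,z)-h(p)|\,k_t(p,dz)\,d\nu'(p)\to0 .
\]
Indeed, this follows from \eqref{moment} when $h$ is continuous with compact support, and \eqref{cover} bounds the left side by a constant times $\|h\|_1$. If $\mu=h\nu'$, the total variation distance from $w\mu_{p,t}$ to $w\nu'_{p,t}$ is at most $2/h(p)$ times the inner integral. So it tends to $0$ in $L^1(\mu)$. This proves the formula for $\mu$.

Finally, let $\mu$ have compact support in the domain of $\lambda$. Then $(\lambda_*\mu)_{\lambda p,t}$ is the normalized image of $\mu_{p,t}$ under
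\[
z\mapsto e^t\big(\lambda_b(v+e^{-t}z)-\lambda_bv\big).
\]
These maps fix $0$ and are uniformly bi-Lipschitz on the support of $\mu_{p,t}$. Their lifts to $\widehat W$ converge locally uniformly to that of $D_p\lambda$. Hence the distance from $(\lambda_*\mu)_{\lambda p,t}$ to $D_p\lambda\cdot\mu_{p,t}$ tends to $0$ as long as $Q(\mu_{p,t})$ stays bounded. Together with \eqref{moment}, the formula for $\mu$ and for $\lambda_*\mu$ gives the equivariance.
\end{proof}

\subsection{A convex function}
Let $\varphi$ be the standard Gaussian density on $W$. In this subsection, measures on $\widehat W$ are projected to $W$. Put
\[
i(m)=-\int\log(m*\varphi)(u)\,\varphi(u)\,du,\qquad C(m,u)=1+\nabla^2\log(m*\varphi)(u).
\]
The matrix $C(m,u)$ is the covariance of the probability measure proportional to $\varphi(u-z)\,dm(z)$. For $g\in\GL(W)$ define $F_p(g)=\int i(g_*m)\,dP_p(m)$. We write $\E_{p,g}$ for the expectation of a function of $C=C(g_*m,u)$ with respect to $dP_p(m)\,\varphi(u)\,du$.

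\begin{lem}\label{convex}
For almost every $p$, all $g$ and all symmetric $A$, the function $s\mapsto F_p(e^{sA}g)$ is of class $C^2$. Moreover,
\[
\frac{d^2}{ds^2}\Big|_{s=0}F_p(e^{sA}g)=\E_{p,g}\|AC-CA\|_{\mathrm{HS}}^2\qquad\text{and}\qquad\E_{p,g}C=\E_{p,g}C^2 .
\]
\end{lem}
\begin{proof}
Let $\mu_0$ be a compactly supported probability measure on $W$. Let $q$ be the density of its convolution with the centered Gaussian law of covariance $\Sigma$, and let $h(\Sigma)=-\int q\log q$. The heat equation $\partial_Sq=\frac12\tr(S\nabla^2q)$, integration by parts and Bochner's formula give the known identities (see \cite{PP09})
\[
\partial_Sh=-\tfrac12\int\tr(S\nabla^2\log q)\,q,\qquad\partial_S^2h=-\tfrac12\int\tr\big((S\nabla^2\log q)^2\big)\,q .
\]
The entropy of $(e^{sA}_*\mu_0)*\varphi$ equals $h(e^{-2sA})+s\tr A$. It also equals $\int i(e^{sA}_*(\mu_0-v))\,d\mu_0(v)$, where $\mu_0-v$ denotes the translate. By the identities above, its second derivative at $s=0$ is $\int b_A(\mu_0-v)\,d\mu_0(v)$, where
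\[
b_A(m)=2\int\big(\tr(A^2C)-\tr(ACAC)\big)\varphi(u)\,du,\qquad C=C(m,u).
\]
Consider
\[
\Psi(m)=i((e^Ag)_*m)+i((e^{-A}g)_*m)-2i(g_*m)-\int_{-1}^1(1-|s|)\,b_A((e^{sA}g)_*m)\,ds .
\]
This function does not change when $m$ is multiplied by a constant. Taylor's formula therefore gives $\int\Psi(\mu_{p,t})\,d\mu(p)=0$, for every $t$ and every compactly supported $\mu\ll\nu'$.

To pass to the limit, let $g$ stay in a compact set and let $m\in\cM$. Then $(g_*m*\varphi)(u)\lesssim(1+|u|)^{d+6}$. Jensen's inequality for $wm$ gives
\[
-\log(g_*m*\varphi)(u)\lesssim|u|^2+Q(m)^{2/5}.
\]
A second application of Jensen's inequality, to the function $e^{|z-u|^2/4}$, gives the same bound for $\tr C(g_*m,u)$. Hence $|i(g_*m)|+|b_A(g_*m)|\lesssim Q(m)^{4/5}$, and these functions are continuous on the sublevel sets of $Q$. By \eqref{moment} and Lemma \ref{scenery}, $\int\Psi\,dP_p=0$ almost everywhere. This holds first for countably many $(g,A)$, and then for all of them by dominated convergence. So $s\mapsto F_p(e^{sA}g)$ is $C^2$, and its second derivative at $0$ is
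\begin{equation}\label{hessian}
2\,\E_{p,g}\big(\tr(A^2C)-\tr(ACAC)\big).
\end{equation}

Since $P_p$ is invariant under dilations, $F_p(e^sg)-F_p(g)$ does not depend on $g$. It is therefore linear in $s$, and \eqref{hessian} is unchanged when a scalar is added to $A$. Expanding, we get $\E_{p,g}\tr(AC)=\E_{p,g}\tr(AC^2)$ for all symmetric $A$. So $\E_{p,g}C=\E_{p,g}C^2$, and we may replace $\tr(A^2C)$ by $\tr(A^2C^2)$ in \eqref{hessian}.
\end{proof}

\begin{lem}\label{lebesgue}
For almost every $p$, the measure $P_p$ is the Dirac mass at the normalized Lebesgue measure.
\end{lem}
\begin{proof}
Let $y\in Y$ lie above $p$. Since $W$ has type $d-1$, a point of $H_y$ defines a conformal structure on $W$. Represent it by a matrix $g$ with $|\det g|=1$, which is unique up to the left action of $\mathrm O(d)$. In this way $F_p$ defines a function $F_y$ on $H_y$. Geodesics have the form $e^{sA}g$, where $A$ runs through the image of the traceless symmetric $2\times2$ matrices in the irreducible representation of dimension $d$. So $F_y$ is convex by Lemma \ref{convex}. By Lemma \ref{scenery} and the linearity under dilations noted above, it is equivariant up to additive constants.

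Let $L_y$ be the intersection of the closures in $\oH_y$ of the sets $\{F_y\le c\}$, for $c>\inf F_y$. This is a non-empty compact convex set, and it is equivariant. If it were a point or a segment, its extreme points would give a direction field. So $L_y$ has interior, and $F_y$ is constant there. Choose $g$ representing an interior point. By Lemma \ref{convex} and Schur's lemma, $C(g_*m,u)$ is a scalar $c(u)$, for $P_p$-almost every $m$ and all $u$.

Now $C(g_*m,\cdot)$ is the Hessian of the logarithmic Laplace transform of $\varphi\cdot g_*m$. As $d\ge2$, a scalar Hessian is constant. Hence $\varphi\cdot g_*m$ is a multiple of a Gaussian law with covariance $c$. If $c=0$, then $m$ is finite. If $c>0$, then $g_*m$ has density proportional to
\[
\exp\big(\tfrac12(1-c^{-1})|z|^2+\langle a,z\rangle\big)
\]
for some $a$. Since $\int w\,dm<\infty$, we must have $c\le1$, and $a=0$ if $c=1$. The identity $\E_{p,g}C=\E_{p,g}C^2$ then forces $c\in\{0,1\}$. So $m$ is either finite or Lebesgue.

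A finite measure on $\widehat W$ projects, after normalization, to a probability measure on $\bP(W)$. If finite measures had positive probability, their average would contradict Lemma \ref{tensor}.
\end{proof}

\subsection{Proof of Proposition \ref{dichotomy}}
For a function $k$ on $W$ put $k_t(z)=e^{dt}k(e^tz)$. Convolutions are taken along the fibres. If $k$ is continuous with compact support and has integral zero, then
\[
\|\mu*k_t\|=\int\Theta(\mu_{p,t})\,d\mu(p),\qquad\Theta(m)=\int\frac{|m*k|(u)}{(m*\varphi)(u)}\,\varphi(u)\,du .
\]
The function $\Theta$ is bounded and continuous, and it vanishes at Lebesgue measure. So Lemma \ref{lebesgue} gives
\begin{equation}\label{swap}
\Lim\|\mu*k_t\|=0 .
\end{equation}

Fix a smooth compactly supported probability density $\varrho$ on $W$. If $\mu$ has compact support in the domain of $\lambda$, then
\begin{equation}\label{commute}
\Lim\|\lambda_*(\mu*\varrho_t)-(\lambda_*\mu)*\varrho_t\|=0 .
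\end{equation}
To see this, cut $\mu$ into pieces on which $D_p\lambda$ is $\delta$-close to a constant matrix $L$. For such a piece and for large $t$, the measure $\lambda_*(\mu*\varrho_t)$ is within $O(\delta)\|\mu\|$ of $(\lambda_*\mu)*(L_*\varrho)_t$, as one checks on point masses. By \eqref{swap} we may replace $L_*\varrho$ by $\varrho$.

For compactly supported $\mu\ll\nu'$ put $\xi^\mu_t(b,\cdot)=(\mu_b*\varrho_t)^{1/2}$. As $\mu_b$ is singular, these vectors concentrate on sets of vanishing Lebesgue measure. So they tend weakly to $0$ in $L^2(W)$ as $t\to\infty$. Let $\sigma_\mu$ be their defect measure on $B\times W\times\bP(W^*)$, obtained by integrating against $\beta$ and applying $\Lim$. It projects to $\mu$.

For continuous $f\ge0$ we have $\|\xi_t^{f\mu}-f^{1/2}\xi^\mu_t\|_2\to0$, hence $\sigma_{f\mu}=f\sigma_\mu$. Since $\|\xi^\mu_t-\xi_t^{\mu'}\|_2^2\le\|\mu-\mu'\|$, this extends to $f\in L^1(\mu)$. Therefore $\sigma_\mu=\int\delta_p\otimes\eta_p\,d\mu(p)$, for a field $\eta_p\in\Prob(\bP(W^*))$ which does not depend on $\mu$. By \eqref{commute}, the unitary induced by $\lambda$ sends $\xi_t^\mu$ to $\xi_t^{\lambda_*\mu}$, up to an error that vanishes under $\Lim$. So $\eta$ is equivariant, which contradicts Lemma \ref{tensor}.\qed

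\section{Measures carried by graphs}

Proposition \ref{dichotomy} leaves two situations in which one coordinate is a countably valued function of absolutely continuous ones.

\begin{prop}\label{graphs}
Let $\nu$ be undirected.
\begin{enumerate}[(I)]
\item Assume that $x$ and $x'$ have absolutely continuous laws, and that the conditional law of each given the other is atomic. Then there is $\Phi\in\GL_3(\R)$ such that $x'=\Phi x$ on a set of positive measure.
\item Assume that $(x,x')$ has an absolutely continuous law, and that the conditional law of $y$ given $(x,x')$ is atomic. Then there are measurable equivariant fields of lines $\ell_y$ complementary to $\im y$, and of planes $\ell'_y$ complementary to $\ker y$.
\end{enumerate}
\end{prop}

\subsection{A linear equation}
In both cases we construct a set $Y_1\subset Y$ of positive measure and a map from $Y_1$ onto a bounded set $A\subset\R^n$, which sends $\nu$ to a measure equivalent to Lebesgue measure on $A$. We also construct a bounded measurable function $\psi:A\to\R^N$ such that
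\begin{equation}\label{linear}
\psi(\lambda p)=\pm M_\lambda(p)\psi(p)\qquad\text{for }p\in A_\lambda .
\end{equation}
Here $\lambda$ acts on $\R^n$ by a partially defined smooth map, $M_\lambda$ is smooth with values in $\GL_N(\R)$, and $A_\lambda$ is the set of $p\in A$ above which $\lambda$ sends $Y_1$ into $Y_1$.

\emph{Case (I).} Take $n=2$ and $N=3$. By the Lusin--Novikov theorem we may choose
\[
Y_1=\{y\mid x=[1,p],\ x'=[1,\phi(p)],\ p\in A\},
\]
where $\phi$ is a bounded injection which preserves the Lebesgue class. Let $J$ be its measure-theoretic Jacobian, which we may assume bounded above and below. Put $\psi(p)=J(p)^{-1/3}(1,\phi(p))$. For $\lambda=(g,h)$ write $g^{-T}(1,p)=j_g(p)(1,\lambda p)$. The Jacobian of $p\mapsto\lambda p$ is $|j_g|^{-3}$, and similarly for $h$. The chain rule then gives \eqref{linear} with $M_\lambda=j_g^{-1}h$. This transformation rule takes affine maps $\R^2\to\R^3$ exactly to affine maps.

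\emph{Case (II).} Take $n=N=4$. Let $Y_1$ be a graph over a set $A$ in a product of affine charts of $X\times X'$. Trivialize $V/x'$ and $x^\perp$ smoothly over these charts. Let $\psi(p)\in M_2(\R)$ be the matrix of $y$, scaled to have determinant $\pm1$. It is bounded after shrinking $A$. Then \eqref{linear} holds, where $M_\lambda(p)$ is left and right multiplication by matrices of determinant $\pm1$ that depend smoothly on $p$.

\smallskip
In both cases the tangent space $\R^n$ is a sum of one or two planes of type $1$. The quotient $\R^N/\R\psi(p)$ has type $j$, with $j=1$ in case (I) and $j=2$ in case (II).

A \emph{model} is an affine map $\R^n\to\R^N$ in case (I), and a constant map in case (II). Put $\rho_k=1/k$. Let $\tau_k$ be the infimum of the numbers $\tau$ for which there is a function $a$, equal to a model on each cube of the grid $\rho_k\Z^n$, with $|\psi-a|\le\tau$ on three quarters of $A$.

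Suppose that $\tau_k=0$ for some $k$, in case (I). On some cube, $\psi$ is then approximated arbitrarily well by affine maps, on sets of measure bounded below. These maps are bounded, so $\psi$ agrees with one of their limits on a set of positive measure. This means that $x'=\Phi x$ there, and $\Phi$ is invertible because the law of $x'$ is absolutely continuous. So in case (I) we assume that $\tau_k>0$ for all $k$, and we look for a contradiction. Define
\[
t_k=2\tau_k\ \text{ in case (I)},\qquad t_k=\max(2\tau_k,\rho_k)\ \text{ in case (II)}.
\]
Choose piecewise models $a_k$ with $|\psi-a_k|\le t_k$ on three quarters of $A$. In case (II), $t_k\to0$ by Lebesgue's differentiation theorem, and we take the $a_k$ uniformly bounded.

The \emph{transport} of a function $a$ by $\lambda$ is $a^\lambda=\pm M_\lambda^{-1}\cdot(a\circ\lambda)$, with the sign of \eqref{linear}. In case (I) the transport of a model is a model. In case (II), on a cube of side $O(\rho_k)$, the transport of a bounded model is the sum of a model, an affine map of size $O(t_k)$, and an error $o(t_k)$.

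\subsection{The ultrapower}
Let $\bA$ be the ultrapower of $A$ along $\cU$, with the Loeb measure of normalized Lebesgue measure. A point $\bp=(p_k)$ has a standard part $p=\lim_\cU p_k$, which lies in $A$ almost surely. Each $\lambda$ acts on the set of $\bp$ with $p\in A_\lambda$, and its Radon--Nikodym derivative depends only on $p$. So the conditional law given $p$ of an equivariant random variable is equivariant. In particular, Lemma \ref{tensor} applies to equivariant fields over $\bA$.

Translations are continuous on $L^1$. Hence $A$, $A_\lambda$ and the sign in \eqref{linear} are asymptotically constant at scale $\rho_k$ around almost every $\bp$. We absorb the sign into $M_\lambda$.

\begin{lem}\label{ergodic}
Every invariant measurable subset of $\bA$ is null or conull.
\end{lem}
\begin{proof}
Represent the set by a sequence $S_k\subset A$. The weak limit of $1_{S_k}$ is invariant, hence equal to a constant $c$ on $A$. The defect measure of $\xi_k=1_{S_k}-c1_A$ projects to $c(1-c)1_A\,dp$. Since the $\xi_k$ are uniformly bounded, multiplying them by a bounded measurable function $f$ multiplies this measure by $|f|^2$. Moreover $\xi_k\circ\lambda-\xi_k\to0$ in measure on $A_\lambda$. So if $0<c<1$, the defect measure disintegrates into an equivariant field of probability measures on $\bP((\R^n)^*)$. This contradicts Lemma \ref{tensor}.
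\end{proof}

Call a function on $\bA$ \emph{slow} if it is measurable for the $\sigma$-algebra generated by the internal unions of cubes of side $2^{-i}\rho_k$, with $i\in\mathbb N$ fixed. We shall use three elementary facts.
\begin{itemize}
\item[(S1)] The slow functions are the limits in measure of ultralimits of functions with Lipschitz constant $O(1/\rho_k)$. So $\Lambda$ preserves slowness, and commutes with conditioning on slow functions.
\item[(S2)] If $\lim_\cU w_k$ is slow, then for almost every $\bp$ the functions $u\mapsto w_k(p_k+\rho_ku)$ converge locally in measure along $\cU$. Indeed, this is clear for step functions, and the general case follows by Fubini's theorem and the Borel--Cantelli lemma.
\item[(S3)] If $d_k$ is affine on each set $R\cap\lambda^{-1}R'$, where $R$ and $R'$ are cubes of the grid $\rho_k\Z^n$, then $\lim_\cU d_k\in\R^N\cup\{\infty\}$ is slow. Indeed, an affine map on the unit cube is either $L$-Lipschitz, or larger than $\sqrt L$ outside a set of measure $O(L^{-1/2})$.
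\end{itemize}

\begin{lem}\label{limit}
For almost every $\bp$ there are models $b_k$ such that
\[
f_\bp(u)=\lim_\cU\frac{(\psi-b_k)(p_k+\rho_ku)}{t_k}
\]
exists locally in measure on $\R^n$, and is finite almost everywhere.
\end{lem}
\begin{proof}
Let $w=\lim_\cU(\psi-a_k)/t_k$, a function from $\bA$ to $\R^N\cup\{\infty\}$. Let $\mu_\bp$ be its conditional law given the slow functions. The slow set $\bH=\{\bp\mid\mu_\bp(\R^N)>1/2\}$ has positive measure.

{\sc Step 1.} The function $w$ is finite on $\bH$.

By (S3), $d_\lambda=\lim_\cU(a_k-a_k^\lambda)/t_k$ is slow. It is finite wherever $w$ and $w\circ\lambda$ are both finite. On $\bH\cap\lambda^{-1}\bH$ this has positive conditional probability, so $d_\lambda$ is finite there. By \eqref{linear},
\begin{equation}\label{w}
w(\lambda\bp)=M_\lambda(p)\big(w(\bp)+d_\lambda(\bp)\big)\qquad\text{on }\bH\cap\lambda^{-1}\bH .
\end{equation}
So the set where $w$ is finite is invariant for the relation restricted to $\bH$. It is conull in $\bH$ by Lemma \ref{ergodic}.

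{\sc Step 2.} The function $w$ is slow on $\bH$.

By \eqref{w}, the law of $w(\bp)-z$, with $z$ distributed according to $\mu_\bp$, is equivariant. Lemma \ref{tensor}, applied to $\R^N/\R\psi(p)$, shows that $w(\bp)-z\in\R\psi(p)$ almost surely. The number
\[
\mu_\bp\{z\mid w(\bp)-z\in(0,\infty)\,\psi(p)\}
\]
is an invariant function of $\bp$, hence constant by Lemma \ref{ergodic}. It is the rank of $w(\bp)$ within its own conditional law, which is carried by a line. A constant rank forces this law to be a Dirac mass.

{\sc Step 3.} A single sequence of models works on all of $\R^n$.

The translates of $\bH$ cover $\bA$. So $\bA$ has a countable partition into slow sets, on each of which $\lim_\cU(\psi-a_k^\lambda)/t_k$ is finite and slow for a suitable $\lambda$. Apply (S2) at a typical $\bp$, and recall that a sequence of affine maps converges along $\cU$ either to an affine map or almost everywhere to $\infty$. We find that for every sequence of models $b_k$, the limit in the statement exists with values in $\R^N\cup\{\infty\}$. Call the set on which it is finite a \emph{cell}, provided it is not null. Two cells are equal or disjoint up to null sets, and countably many of them cover $\R^n$.

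This partition depends measurably on $\bp$, and it is equivariant under $D_p\lambda$. Replacing $p_k$ by $p_k+\rho_kv$ preserves the measure and the standard part, and translates the partition. So the conditional probability, given $p$, that $u$ and $v$ lie in the same cell has the form $c_p(u-v)$. The function $c_p$ is continuous and positive definite, and $c_p(0)=1$. By Bochner's theorem it is the Fourier transform of a probability measure on $(\R^n)^*$, which depends equivariantly on $p$. By Lemma \ref{tensor} this measure is $\delta_0$. So $c_p=1$, and there is only one cell.
\end{proof}

\subsection{The limit is affine}
The function $f_\bp$ is well defined modulo models. Its conditional law given $p$ is invariant under translations of $\R^n$. By \eqref{linear} we have, modulo models,
\begin{equation}\label{feq}
f_{\lambda\bp}(D_p\lambda\,u)=M_\lambda(p)f_\bp(u)+\theta\,(\partial_uM_\lambda)(p)\psi(p).
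\end{equation}
In case (II), $\theta=\lim_\cU\rho_k/t_k\in[0,1]$. In case (I) the last term is omitted.

\begin{lem}\label{affine}
For almost every $\bp$, the function $f_\bp$ is affine.
\end{lem}
\begin{proof}
Let $\bar f$ be the image of $f_\bp$ in $\R^N/\R\psi(p)$, and put $\Delta_uf=f(\cdot+u)-f$. We first show that $\bar f$ is a polynomial.

Let $S_p(u,u')$ be the conditional law of $\Delta_u\Delta_{u'}\bar f(v)$ given $p$. It does not depend on $v$ and is continuous in $(u,u')$. By \eqref{feq} it is equivariant. Fix one of the planes $T\subset\R^n$ of type $1$. Choose measurable Euclidean structures on $E_y$ and on the twisting line bundles. Then $\lambda$ acts on $T$ by $\pm e^{\kappa_1}c$ and on $\R^N/\R\psi(p)$ by $\pm e^{\kappa_2}\Sym^jc$, where $|\det c|=1$ and $\kappa=(\kappa_1,\kappa_2)$ is a cocycle. Up to a null set, $Y_1$ is a countable union of sets $K$ on which $S_p(u,u')\to\delta_0$ uniformly as $(u,u')\to0$.

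Let $y$ be a typical point of such a set $K$. Lemma \ref{recurrence} gives infinitely many directions $e$ with the following property. There are $\lambda_i$ such that $\lambda_iy\in K$, the values $\kappa(\lambda_i,y)$ are bounded, and the corresponding matrices $c_i$ tend to infinity, with most contracted unit vectors $e_i\to e$. Then $c_ie_i\to0$. By equivariance, the image of $S_p(se_i,s'e_i)$ under $\Sym^jc_i$ tends to $\delta_0$, for all $s,s'\in\R$. The linear form most expanded by $\Sym^jc_i$ converges to the quotient map $l_e:\Sym^jE\to\Sym^j(E/\R e)$. We conclude that, almost surely,
\begin{equation}\label{mautner}
\Delta_{se}\Delta_{s'e}\,(l_e\circ\bar f)=0\qquad\text{for all }s,s'\in\R .
\end{equation}

Take $j+2$ such directions, and call them $e_0,\dots,e_{j+1}$. Any $j+1$ of the corresponding forms are a basis of the dual space. So $l_{e_0}\circ\bar f$ is killed by every operator $\Delta_{se_0}\Delta_{s'e_0}$, and also by every product $\prod_{i\ge1}\Delta_{s_ie_i}\Delta_{s_i'e_i}$. Given $u\in T$ and $i\ge1$, write $u=r_ie_0+s_ie_i$. Then $\Delta_u$ is the sum of $\Delta_{s_ie_i}$ and a translate of $\Delta_{r_ie_0}$. Expand $\Delta_u^{3(j+1)}$, using this decomposition three times for each $i$. Every term contains either two differences along $e_0$, or two along each $e_i$. Hence $\Delta_u^{3(j+1)}$ kills $l_{e_0}\circ\bar f$, and by symmetry it kills $\bar f$.

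This applies to each plane $T$. So for some $m$ we have $\Delta_u^m\bar f=0$ for all $u\in\R^n$. This identity expresses $\bar f(v)$ through the values $\bar f(v+iu)$, so the measurable function $\bar f$ is locally essentially bounded. It is then a polynomial, by Fr\'echet's theorem.

In case (II), $\psi$ takes values in the hypersurface $|\det|=1$, and $t_k\to0$. So the increments of $f_\bp$ lie in the tangent space at $\psi(p)$, which is complementary to $\R\psi(p)$. Thus $f_\bp$ is a polynomial. Its law modulo constants is invariant under translations, so its degree is at most one.

In case (I), suppose that $\bar f$ has degree $m\ge2$. Its leading term is an equivariant non-zero vector in a sum of bundles of types $m-1$ and $m+1$, which Lemma \ref{tensor} forbids. So, modulo affine maps, $f_\bp=f_0\,\psi(p)$ for a scalar function $f_0$. The argument above applies to $f_0$ with $j=0$, and shows that $f_0$ is a polynomial. A leading term of degree $m\ge2$ would have type $m$, which is again impossible.
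\end{proof}

\begin{proof}[Proof of Proposition \ref{graphs}]
Note first that if $f_\bp$ is almost surely a model, then $\tau_k/t_k\to0$ along $\cU$. Indeed, on most cubes $\psi$ is then within $o(t_k)$ of a model, outside a vanishing proportion of the cube. In case (I) this contradicts $t_k=2\tau_k$, and we are done.

In case (II), let $s_\bp$ be the linear part of $f_\bp$. It belongs to a sum of bundles of types $1$ and $3$. If $\theta=0$, then $s_\bp$ is equivariant by \eqref{feq}, so it vanishes. Then both $\tau_k$ and $\rho_k$ are $o(t_k)$, which is absurd. Hence $\theta>0$, and \eqref{feq} says that the graph of $s_\bp/\theta$ is an equivariant subspace of $T_yY$, complementary to the fibre. The difference of two samples of $s_\bp$, independent given $p$, vanishes by Lemma \ref{tensor}. So this subspace depends only on $y$. In particular, we have an equivariant lift of $T_xX$ to the tangent space of the slice $\{x'=\text{constant}\}$.

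Such lifts form an affine space over a sum of two bundles, of types $1$ and $3$. A line $\ell$ complementary to $\im y$ defines one of them, by moving $\im y$ while keeping the projective class of $y$ modulo $\ell$ fixed. Take coordinates in which $\im y=\R^2\times0$ and $\ell=\R(r,1)$, and write nearby planes as graphs of linear forms $z$. Then this lift sends $z$ to the traceless part of $r\otimes z$. So the lifts defined by lines form exactly one coset of the summand of type $1$. By Lemma \ref{tensor}, applied to the quotient of type $3$, our lift lies in this coset. It therefore comes from a unique line $\ell_y$. Transposition exchanges the roles of $x$ and $x'$, and gives $\ell_y'$.
\end{proof}

\section{Decay of matrix coefficients}

\begin{prop}\label{decay}
Let $\nu$ be an ergodic quasi-invariant measure on $Y$. Assume that $\nu$ is absolutely continuous, or that it satisfies both the assumptions and the conclusion of Proposition \ref{graphs}.(II). Then every covariant representation with spectral measure $\nu$ is tempered.
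\end{prop}
\begin{proof}
Replace $\nu$ by a convenient equivalent $\sigma$-finite measure, with Radon--Nikodym cocycle $J_\lambda$. For a set $\Omega$ of finite positive measure put
\[
c(\lambda)=\int_{\Omega\cap\lambda^{-1}\Omega}J_\lambda^{1/2}\,d\nu .
\]
The representation acts on sections of a field of Hilbert spaces over $Y$. If $\xi$ is a bounded section supported in $\Omega$, its coefficient is bounded by $\|\xi\|_\infty^2\,c(\lambda)$. By ergodicity, these sections generate the representation. By (T1), it is enough to find $\Omega$ such that $c\in\ell^{2+\eps}(\Lambda)$ for all $\eps>0$.

Assume first that $\nu$ is absolutely continuous. The representation of $G\times G$ on $L^2(Y)$ is induced from the stabilizer of a point of $X\times X'$. This stabilizer acts on $L^2(\PGL_2(\R))$ through a quotient $\PGL_2(\R)\times\PGL_2(\R)$ with amenable kernel. The two-sided regular representation of $\PGL_2(\R)$ is tempered by the Plancherel theorem, and induction preserves temperedness. So $L^2(Y)$ is tempered for $G\times G$. Take $\Omega$ compact, and enlarge it to a compact set invariant under $\mathrm{SO}(3)\times\mathrm{SO}(3)$. Then (T2) gives the required bound.

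In the second case, we use the measure obtained by integrating the counting measure on the atoms against the rotation invariant measure on $X\times X'$. The map $y\mapsto(y,\ell_y,\ell_y')$ is equivariant, and takes values in $(G\times G)/L$, where
\[
L=\big\{(\diag(am,*),\diag(a'm,*))\in G\times G\ \big|\ m\in\GL_2(\R),\ |\det m|=1,\ a,a'\in\R^*\big\}.
\]
Choose $\Omega$ so that it injects into $X\times X'$ and has relatively compact image in $(G\times G)/L$. Put $N(g)=s_1/s_3$ and $N(g,h)=N(g)N(h)$.

The Jacobian of $g$ on $\bP(V)$ at a unit vector $v$ is $|gv|^{-3}$. In singular coordinates,
\[
|gv|\ge(s_1|v_1|)^{2/3-\delta}(s_2|v_2|)^{1/3}(s_3|v_3|)^{\delta}.
\]
For $0<\delta<1/3$ this gives $\int|gv|^{-3/2}\,dv\lesssim N(g)^{-1/2+3\delta/2}$. The same holds on $\bP(V^*)$. Therefore $c(\lambda)\lesssim N(\lambda)^{-1/2+3\delta/2}$. Given $\eps>0$, we thus find $\alpha>1/2$ with $c^{1+\eps}\lesssim N^{-\alpha}$.

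By the Cauchy--Schwarz inequality, $2c(\lambda)\le\nu(\Omega\cap\lambda^{-1}\Omega)+\nu(\Omega\cap\lambda\Omega)$. Since $N(\lambda^{-1})=N(\lambda)$, we obtain
\[
\sum_\lambda c(\lambda)^{2+\eps}\lesssim\int_\Omega\ \sum_{\lambda\,:\,\lambda y\in\Omega}N(\lambda)^{-\alpha}\,d\nu(y).
\]
Lift the image of $\Omega$ to a compact set $K\subset G\times G$, and let $q\in K$ lift $y$. If $\lambda y\in\Omega$, then $\lambda q\in Kl_\lambda$ for some $l_\lambda\in L$, and $N(\lambda)$ is comparable to $N(l_\lambda)$. Since $\Lambda$ is discrete, a right translate of a fixed compact neighbourhood in $L$ contains $l_\lambda$ for boundedly many $\lambda$. So the inner sum is at most a constant times $\int_LN^{-\alpha}$.

For $g=\diag(am,*)$ we have $N(g)\ge\|m\|^2$ and $N(g)\ge\|m\|\,|a|^{\pm3}$. Hence
\[
N(g)\ge\|m\|^{2-\delta}\max(|a|,|a|^{-1})^{3\delta}.
\]
The set $\{\|m\|\le R\}$ has Haar measure $O(R^2)$, and $\alpha(4-2\delta)>2$ for small $\delta$. So the integral converges.
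\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
We apply Proposition \ref{dichotomy} repeatedly. If (i) fails, then $x$ and $x'$ have absolutely continuous laws. If their joint law is not absolutely continuous, then the conditional law of each given the other is atomic, and Proposition \ref{graphs}.(I) gives (ii). If the joint law is absolutely continuous, then the conditional law of $y$ is absolutely continuous or atomic. In either case Proposition \ref{decay} gives (iii), with the help of Proposition \ref{graphs}.(II) in the atomic case.
\end{proof}

\section{Application to $\SL_3(\Z)$}

\subsection{The rational part of the boundary}
In this subsection $\Gamma=\SL_3(\Z)$. Let $Y_0$ be the set of $y\in Y$ such that $x$ is rational, or $x'$ is rational, or $x'=\Phi x$ for exactly one $\Phi\in\PGL_3(\Q)$. It is an invariant Borel set.

\begin{lem}\label{rational}
An undirected measure satisfying (i) or (ii) of Theorem \ref{classification} is carried by $Y_0$.
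\end{lem}
\begin{proof}
Suppose that the law of $x$ has an irrational atom $x_0$. Some field automorphism of $\C$ moves $x_0$ to another point of $\bP(V^*\otimes\C)$, and this point is fixed by the stabilizer of $x_0$ in $\Gamma$. Its image in $\bP((V^*/x_0)\otimes\C)$ defines a direction field on $\{x=x_0\}$, a contradiction. The same argument applies to $x'$.

Assume now (ii), and put $Y_\Phi=\{y\mid x'=\Phi x\}$. Distinct projective maps agree only on a Lebesgue null set. So if $(g,h)$ sends a non-null subset of $Y_\Phi$ into $Y_\Phi$, then $h\Phi=\Phi g^{-T}$. Let $\Lambda_\Phi$ be the group of such pairs, and consider the linear system
\begin{equation}\label{system}
h\Psi=\Psi g^{-T}\qquad\text{for all }(g,h)\in\Lambda_\Phi .
\end{equation}
If it has a solution $\Psi$ not proportional to $\Phi$, then for almost every $x$ the image of $\Psi x$ is a line in $V/x'$. This is a direction field on $Y_\Phi$. So the solutions form a line. Since the system has rational coefficients, $\Phi$ is proportional to a rational matrix. Almost every point of $Y_\Phi$ lies in no other $Y_{\Phi'}$ with $\Phi'$ rational. Hence $\nu(Y_0)>0$, and we conclude by ergodicity.
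\end{proof}

On $Y_0$ itself there need not be any direction field. We find one upstairs, by taking a second projective limit along the ultrafilter.

\begin{lem}\label{integrality}
There is a Borel equivariant field $\eta_\omega\in\Prob(\oH_{y(\omega)})$ on the set $\{\omega\in Z_+\mid y(\omega)\in Y_0\}$.
\end{lem}
\begin{proof}
All limits are taken as $\gamma\to\omega$. Note that $s_3(\gamma)\to0$.

Suppose that $x$ is spanned by an integer vector $\xi$. Let $v_\gamma$ be a unit vector with $|\gamma v_\gamma|=s_3(\gamma)$, so that $[v_\gamma]\to x'$. We have $|\xi^T\gamma|\ge1$ by integrality, while $\xi^T\gamma v_\gamma\to0$. So the linear form $\lim[\xi^T\gamma]$ vanishes on $x'$, and it defines a line in $V/x'$. If $x$ is irrational and $x'$ is spanned by an integer vector $v$, then in the same way $\lim[\gamma v]$ is a line in $\im y$.

In the remaining case, $x'=\Phi x$ for an integer matrix $\Phi$ which is unique up to a scalar. The element $(g,h)$ replaces $\Phi$ by $h\Phi g^T$, and $\gamma\Phi$ by $g\gamma\Phi g^T$. Write $\gamma\Phi=S_\gamma+A_\gamma$, with $S_\gamma$ symmetric and $A_\gamma$ skew. A skew $3\times3$ matrix is singular, so $S_\gamma\ne0$, and hence $\|S_\gamma\|\ge1/2$. The limit $S=\lim[S_\gamma]$ is an equivariant quadratic form on $V^*$, up to a scalar.

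We claim that $x^TSx=0$. If $y\Phi$ is not skew, then $S$ is its symmetric part, and the claim follows from $y\Phi x=0$. If $y\Phi$ is skew, then $\|S_\gamma\|=o(\|A_\gamma\|)$. Let $a_\gamma$ be the vector such that $A_\gamma$ is the cross product with $a_\gamma$. Then $|a_\gamma|\to\infty$ and $[a_\gamma]\to\ker(y\Phi)=x$. We have the identity
\[
\det\Phi=\det(S_\gamma+A_\gamma)=\det S_\gamma+a_\gamma^TS_\gamma a_\gamma .
\]
Dividing by $\|S_\gamma\|\,|a_\gamma|^2$ and taking the limit proves the claim.

Thus $Sx\subset x^\perp=E_y$. If $Sx\ne0$, it is a line in $E_y$. Otherwise $S$ is a non-zero element of $\Sym^2E_y$, and we take the uniform measure on its roots. The construction is Borel and equivariant in each case.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\ell^\infty(\Gamma)/c_0(\Gamma)=C(\partial\Gamma)$, a faithful representation of the Calkin algebra gives a covariant representation of $(C(\partial\Gamma),\Lambda)$. So it is enough to prove the second assertion. The part carried by $Z_0$ was treated in Section 3. Inversion exchanges $Z_+$ and $Z_-$, so we may assume that the representation is carried by $Z_+$.

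Let $\Gamma=\SL_3(\Z)$. The part lying over $Y_0$ is tempered by Lemmas \ref{integrality} and \ref{amenable}. The rest is a covariant representation of $(C_0(Y),\Lambda)$ carried by $Y\setminus Y_0$. Passing to cyclic summands, we may assume that it is separable. We disintegrate it along the ergodic decomposition of its spectral measure. A component with a direction field is tempered by Lemma \ref{amenable}. An undirected component satisfies (iii) of Theorem \ref{classification}, by Lemma \ref{rational}. So the representation is tempered.

Let now $\Gamma$ come from a division algebra $D$, with $D\otimes\R=M_3(\R)$. The same argument works with $Y_0=\emptyset$, once we rule out (i) and (ii) for undirected measures.

Every non-zero element of $D$ is invertible, so $1$ is not an eigenvalue of any non-trivial element of $\Gamma$. The stabilizer of a point of $X$ or $X'$ therefore embeds in $\R^*$. Being amenable, it preserves a probability measure on the corresponding closed disc. This rules out (i).

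In case (ii), the $\Q$-span of the elements $g$ with $(g,h)\in\Lambda_\Phi$ is either a field or $D$. If it is a field, then a non-scalar matrix commutes with all the $g^{-T}$. So \eqref{system} has a solution not proportional to $\Phi$, and we get a direction field as before. If it is $D$, then $g\mapsto\Phi g^T\Phi^{-1}$ is an anti-automorphism of $D$. This is impossible, because $D$ has order $3$ in the Brauer group of $\Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ideal}]
The group $\Gamma$ has property (T) and infinite conjugacy classes. So $\mathcal A=C^*(\pi(\Lambda))$ is irreducible. It contains the projection onto $\C\delta_e$, which is the image of the Kazhdan projection of the diagonal subgroup. Hence $\mathcal A$ contains the compact operators, and so does each of its non-zero closed ideals.

By Theorem \ref{main}, the image of $\mathcal A$ in the Calkin algebra is a quotient of $C^*_r(\Gamma)\otimes_{\min}C^*_r(\Gamma)$. This algebra is simple, because $C^*_r(\Gamma)$ is simple \cite{BCH94}. The first two claims follow. Since $\Gamma$ is exact, a unital completely positive section would make it bi-exact by \cite[Lemma 15.1.4]{BO08}, contrary to \cite{Sa09}.
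\end{proof}

\begin{thebibliography}{BEFR25}

\bibitem[AO75]{AO75} C.~A. Akemann and P.~A. Ostrand, \emph{On a tensor product $C^*$-algebra associated with the free group on two generators}, J. Math. Soc. Japan \textbf{27} (1975), 589--599.

\bibitem[Ba24]{Ba24} J.~Bassi, \emph{On inner-amenability and boundary actions}, arXiv:2410.01447.

\bibitem[BR21]{BR21} J.~Bassi and F.~R\u{a}dulescu, \emph{A mixing property for the action of $\SL(3,\Z)\times\SL(3,\Z)$ on the Stone-\v{C}ech boundary of $\SL(3,\Z)$}, arXiv:2111.13885.

\bibitem[BCH94]{BCH94} M.~Bekka, M.~Cowling and P.~de la Harpe, \emph{Some groups whose reduced $C^*$-algebra is simple}, Publ. Math. IH\'ES \textbf{80} (1994), 117--134.

\bibitem[BQ11]{BQ11} Y.~Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. (2) \textbf{174} (2011), 1111--1162.

\bibitem[BIP21]{BIP21} R.~Boutonnet, A.~Ioana and J.~Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{54} (2021), 445--482.

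\bibitem[BEFR25]{BEFR25} A.~Brown, A.~Eskin, S.~Filip and F.~Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem[BRH17]{BRH17} A.~Brown and F.~Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. \textbf{30} (2017), 1055--1132.

\bibitem[BO08]{BO08} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics, vol.~88, Amer. Math. Soc., 2008.

\bibitem[Bu91]{Bu91} M.~Burger, \emph{Kazhdan constants for $\SL(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

\bibitem[CM17]{CM17} C.~T. Conley and B.~D. Miller, \emph{Measure reducibility of countable Borel equivalence relations}, Ann. of Math. (2) \textbf{185} (2017), 347--402.

\bibitem[CHH88]{CHH88} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

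\bibitem[Ge91]{Ge91} P.~G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991), 1761--1794.

\bibitem[Ho10]{Ho10} M.~Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.

\bibitem[MP98]{MP98} P.~M\"orters and D.~Preiss, \emph{Tangent measure distributions of fractal measures}, Math. Ann. \textbf{312} (1998), 53--93.

\bibitem[Oz04]{Oz04} N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004), 111--117.

\bibitem[Oz09]{Oz09} N.~Ozawa, \emph{An example of a solid von Neumann algebra}, Hokkaido Math. J. \textbf{38} (2009), 557--561.

\bibitem[PP09]{PP09} M.~Payar\'o and D.~P. Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory \textbf{55} (2009), 3613--3628.

\bibitem[Ra11]{Ra11} F.~R\u{a}dulescu, \emph{Unitary representations of the Roe algebra of a discrete group and symmetries}, arXiv:1105.4854.

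\bibitem[Sa09]{Sa09} H.~Sako, \emph{The class $\mathcal S$ as an ME invariant}, Int. Math. Res. Not. (2009), 2749--2759.

\bibitem[Sk88]{Sk88} G.~Skandalis, \emph{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J.~Cuntz)}, $K$-Theory \textbf{1} (1988), 549--573.

\bibitem[Ta90]{Ta90} L.~Tartar, \emph{$H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 193--230.

\end{thebibliography}

\end{document}
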